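# Nodal bubbles for the critical heat equation: general profiles, all dimensions, and a universal $\sqrt t$ rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Del Pino, Musso, Wei and Zheng constructed solutions of the energy-critical heat equation on a bounded domain of dimension $n\ge5$ that blow up in infinite time with a sign-changing "crown" profile. We show that every nondegenerate sign-changing steady state is a blow-up profile, up to conformal transformations, in every smooth bounded domain and every dimension $n\ge3$. If its nodal set has a regular component, we obtain a new rate, $\|u(t)\|_{L^\infty}\asymp\sqrt t$, at any prescribed point and in every dimension. We also extend the known rate to a general class of profiles.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a smooth bounded domain. We consider
$$u_t=\Delta u+f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad f(u)=|u|^{p-1}u,\quad p=\tfrac{n+2}{n-2},\tag{1}$$
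with data in $\mathcal X=H^1_0(\Omega)\cap C(\overline\Omega)$. Functions on $\Omega$ are extended by zero.

**Notation.** We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and product of $\dot H=\dot H^1(\mathbb R^n)$, $|\cdot|_s$ for the $L^s$ norm, and $\langle\cdot,\cdot\rangle$ for the $L^2$ product. Put $\nu=\frac{n-2}2$ and
$$F_{\mu,\xi}(x)=\mu^{-\nu}F\Big(\frac{x-\xi}\mu\Big),\qquad F^*(x)=|x|^{2-n}F\Big(\frac x{|x|^2}\Big),\qquad \Lambda F=\nu F+x\cdot\nabla F .$$

A *steady state* is a nonzero $Q\in\dot H$ with $\Delta Q+f(Q)=0$ in $\mathbb R^n$. Its conformal lift $\widetilde Q$ to $S^n=\mathbb R^n\cup\{\infty\}$ is $C^3$ by elliptic regularity. The Möbius group $G$ acts by $gF=|\det Dg^{-1}|^{\nu/n}F\circ g^{-1}$. Let $\mathcal M=GQ$, with tangent spaces $T_W$.

Following [DKM], $Q$ is *nondegenerate* if the kernel of $\Delta+f'(Q)$ in $\dot H$ is $T_Q$. Its Morse index is denoted by $\kappa$. Elements of $\mathcal M$ and of its tangent spaces satisfy, at infinity,
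$$F(x)=\frac{\ell(F)}{|x|^{n-2}}+\frac{b(F)\cdot x}{|x|^{n}}+O(|x|^{-n}),\qquad \ell(F)=F^*(0),\quad b(F)=\nabla F^*(0).\tag{2}$$

A global solution of (1) *forms a $Q$-bubble at $q$* if there are $\mu(t)\to0$, $\xi(t)\to q$, and $V(t)$ in a compact subset of $\mathcal M$, such that
$$\|u(t)-V(t)_{\mu(t),\xi(t)}\|\to0\qquad(t\to\infty).$$

### Previous results

For the positive profile, Galaktionov and King [GK] studied radial bubbling in a ball. Cortázar, del Pino and Musso [CDM] treated general domains and several bubbles for $n\ge5$, with $\mu\asymp t^{-1/(n-4)}$. Ageno and del Pino [AD] treated $n=3$ under a spectral condition, with an exponential rate. Recent classification results in $\mathbb R^n$, such as [KM], also use the positive profile and its negative.

To my knowledge, the best result for a sign-changing profile is that of del Pino, Musso, Wei and Zheng [DMWZ]. For $n\ge5$ and $q\in\Omega$ they construct a solution with $\mu\asymp t^{-1/(n-4)}$ whose profile is a crown solution $Q_k$ of [DMPP]. Their proof uses the nondegeneracy of $Q_k$ [MW], its symmetries, and its asymptotics as $k\to\infty$.

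### New results

**Theorem A (a new, universal rate).** *Let $n\ge3$ and let $Q$ be nondegenerate. Suppose the zero set of $\widetilde Q$ has a connected component $\Sigma$ on which $\nabla\widetilde Q\ne0$. Then for every $q\in\Omega$ some solution of (1) forms a $Q$-bubble at $q$ with, as $t\to\infty$,*
$$|u(t)|_\infty\asymp\sqrt t,\qquad \mu\asymp t^{-\frac1{n-2}},\qquad |\xi-q|+|\ell(V)|\lesssim\mu,\qquad \|u-V_{\mu,\xi}\|\asymp\mu^{n/2}.$$
*Moreover:*

*(a) If the symmetry group of $Q$ is transitive on $\Sigma$, then $V(t)$ converges modulo $O(n)$.*

*(b) Given a neighbourhood of $q$, there are a nonempty open set $\mathcal U\subset\mathcal X$ and a $\kappa$-dimensional subspace $\mathcal Y\subset\mathcal X$ with the following property. For each $u_0\in\mathcal U$, the space $u_0+\mathcal Y$ contains the datum of such a solution, with blow-up point in that neighbourhood.*

Section 7 shows that the crowns satisfy the hypotheses, so this rate occurs in every dimension $n\ge3$.

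**Theorem B (every nondegenerate profile).** *Let $n\ge3$ and let $Q$ be any nondegenerate sign-changing steady state. Suppose that $\Omega$ is star-shaped with respect to $q$, or that $q\in\Omega$ is sufficiently close to $\partial\Omega$. Then some solution forms a $Q$-bubble at $q$, and $t^{\gamma_1}\lesssim|u(t)|_\infty\lesssim t^{\gamma_2}$ for large $t$. Here $\gamma_1>0$, $\gamma_2=\frac12$ for $n\le4$, and $\gamma_2=\frac{n-2}{2(n-4)}$ for $n\ge5$.*

For $n\ge5$, call $Q$ *balanced* if $\ell(Q)\ne0$ and $\langle\Lambda Q,Z\rangle=0$ for all $Z\in T_Q$ with $\ell(Z)=0$. Let $H(\cdot,q)$ be the harmonic function in $\Omega$ with boundary values $|x-q|^{2-n}$.

**Theorem C (the known rate, with a prescribed profile).** *Let $n\ge5$, let $Q$ be nondegenerate and balanced, and let $q\in\Omega$. Put*
$$\lambda(t)=(c_*t)^{-\frac1{n-4}},\qquad c_*=\frac{(n-4)(n-2)^2|S^{n-1}|\,H(q,q)\,\ell(Q)^2}{2|\Lambda Q|_2^2}.$$
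*Then some global solution satisfies $\|u(t)-Q_{\lambda(t),q}\|\lesssim t^{-\eta}$ for some $\eta>0$, and $\lambda(t)^\nu|u(t)-Q_{\lambda(t),q}|_\infty\to0$.*

Crowns are balanced. Thus Theorem C contains the existence, profile and rate of [DMWZ], although we do not reprove their pointwise expansion of the remainder. In Theorems A and B we do not claim that $V(t)$ converges, except as stated in A(a).

**Method.** We do not use gluing. We prove gradient inequalities near $\mathcal M$ that keep the energy excess below a power of $\mu$. The energy identity then bounds the rate from both sides, and a degree argument removes the unstable modes.

Łojasiewicz inequalities near bubbles appear in [MRS, R] for two-dimensional problems, and the finite-length argument is due to Łojasiewicz. Inversion at a nodal point, which gives a faster-decaying profile, was used in [Y, SWY] for wave and elliptic equations. Topological shooting and corrected modulation parameters are standard tools in blow-up constructions.

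Constants below depend only on $Q,\Omega,q$, unless stated otherwise.

## 2. The flow near the orbit

The group $G$ acts by isometries of $\dot H$ that preserve
$$E(u)=\tfrac12\|u\|^2-\tfrac1{p+1}|u|_{p+1}^{p+1}.$$
Since $\widetilde Q\in C^3$, the map $g\mapsto gQ$ is $C^2$. Every $g$ is an element of $O(n+1)$ followed by a dilation and a translation. Hence $gQ\rightharpoonup0$ when $g$ leaves compact sets, and $\mathcal M$ is a closed embedded $C^2$ submanifold of $\dot H$. Its tangent vectors are
$$D_XW=X\cdot\nabla W+\tfrac\nu n(\operatorname{div}X)W,$$
where $X$ is a conformal Killing field. Such fields are polynomials of degree at most two.

Let $\xi(W)$ and $\mu(W)^2$ be the mean and variance of the normalized measure $|W|^{p+1}dx$. These are $C^1$ functions on $\mathcal M$. Each $W$ is uniquely $V_{\mu,\xi}$ with $V$ in the compact set
$$\mathcal K=\{V\in\mathcal M:\ \mu(V)=1,\ \xi(V)=0\}.$$
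The set $\{g:gQ\in\mathcal K\}$ is compact too. Hence, for $V\in\mathcal K$ and $F\in T_V$,
$$\|V\|_{C^3(B_1)}+\|V^*\|_{C^3(B_1)}\lesssim1,\qquad \|F\|_{C^2(B_1)}+\|F^*\|_{C^2(B_1)}\lesssim\|F\|.\tag{3}$$
Put $\omega=\mu/(\mu^2+|x-\xi|^2)$. By scaling, every $Z\in T_W$ with $\|Z\|\lesssim1$ equals some $D_XW$, with
$$|W|+|Z|\lesssim\omega^\nu,\qquad f'(W)\lesssim\omega^2,\qquad |X|+|x-\xi||\operatorname{div}X|\lesssim\omega^{-1}.\tag{4}$$
Sobolev's inequality gives $|\omega\phi|_2\lesssim\|\phi\|$.

Write $L=E''(W)=I-J$, where $(J\phi,\psi)=\int f'(W)\phi\psi$. The operator $J$ is compact, and $\ker L=T_W$. Let $N_W$ be the negative spectral subspace of $L$. Let $\Pi^0_W,\Pi^-_W$ be the orthogonal projections onto $T_W,N_W$. Eigenfunctions are $C^2$ on the sphere, so these projections are $C^1$ in $W$. By $G$-invariance, their derivatives are bounded and the spectral gap of $L$ is independent of $W$.

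Also by invariance, there is $\delta_0>0$ such that the nearest point $W(u)\in\mathcal M$ is a $C^1$ function on $\{\operatorname{dist}(u,\mathcal M)<\delta_0\}$. For such $u$ we use the notation
$$W=W(u)=V_{\mu,\xi},\quad v=u-W,\quad d=\|v\|,\quad a=\Pi^-_Wv,\quad e=E(u)-E(Q).$$
If $u\in C^2(\overline\Omega)$ vanishes on $\partial\Omega$, we also put
$$\tau=|\Delta u+f(u)|_{L^2(\Omega)}.$$

For $\|\phi\|\le1$, Taylor's formula gives
$$E'(W+\phi)=L\phi+O(\|\phi\|^{1+\frac1n}),\qquad E(W+\phi)-E(Q)=\tfrac12(L\phi,\phi)+O(\|\phi\|^{2+\frac1n}).\tag{5}$$
Since $v\perp T_W$, after decreasing $\delta_0$ we have, for some $c_0>0$,
$$c_0d^2-C\|a\|^2\le e\le Cd^2.\tag{6}$$

We use the standard local theory of (1) [QS]. Solutions depend continuously on their data in $\mathcal X$ and continue as long as they stay bounded. After the initial time they are classical, and $C^1$ in time with values in $H^1_0$.

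**Lemma 1.** *If $\delta_0$ is small and a solution satisfies $d<\delta_0$ on $[t_0,T]$, then*
$$\dot e=-\tau^2,\qquad \|\dot W\|+\|\dot a\|\lesssim\tau/\mu,\qquad|\dot\mu|+|\dot\xi|\lesssim\tau,\tag{7}$$
$$\mu(t)^{-\nu}\lesssim|u(t)|_\infty\lesssim|u(t_0)|_\infty+\sup_{[t_0,t]}\mu^{-\nu}.\tag{8}$$

*Proof.* The first formula is the energy identity. If $Y$ is an eigenfunction of $J$ with eigenvalue at least $1$, then
$$|(u_t,Y)|\le\int f'(W)|Y||u_t|\lesssim\mu^{-1}\tau\|Y\|.$$
Thus $\|\Pi^0_Wu_t\|+\|\Pi^-_Wu_t\|\lesssim\tau/\mu$. Differentiating $\Pi^0_W(u-W)=0$ gives $\dot W=\Pi_W^0u_t+O(d\|\dot W\|)$. Similarly, $\dot a=\Pi^-_Wu_t+O(d\|\dot W\|)$. By scaling, $|\dot\mu|+|\dot\xi|\lesssim\mu\|\dot W\|$. This proves (7).

The lower bound in (8) follows from $|u|_{L^{p+1}(B(\xi,2\mu))}\gtrsim1$.

For the upper bound, let $M=\sup_{[t_0,t]}|u|_\infty$ and $s=M^{1-p}/4$. Apply Duhamel's formula on $[t'-s,t']$ and split $u(t'-s)=W+v$. This gives
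$$|u(t')|_\infty\le C\mu(t'-s)^{-\nu}+Cs^{-\nu/2}\delta_0+sM^p\le C\mu(t'-s)^{-\nu}+M/2,$$
because $s^{-\nu/2}\asymp M$. If $t'<t_0+s$, we have instead $|u(t')|_\infty\le|u(t_0)|_\infty+M/4$. Taking the supremum over $t'\le t$ proves (8). ∎

## 3. The effect of the boundary

Fix $r$ with $B(q,4r)\subset\Omega$, and fix $\chi\in C_c^\infty(B(q,3r))$ equal to $1$ on $B(q,2r)$. Throughout this section, $d,\mu,|\xi-q|\le\delta$ with $\delta$ small.

Let $P$ be the orthogonal projection of $\dot H$ onto $H^1_0(\Omega)$, and let $P^\perp=I-P$. Thus $P^\perp\phi$ equals $\phi$ outside $\Omega$ and is harmonic inside. For $u\in H^1_0(\Omega)$ put
$$h=P^\perp W,\qquad w=u-PW,\qquad\varepsilon=\mu^{1/4}+d^{1/n}.$$
Then $v=w-h$ and $d^2=\|w\|^2+\|h\|^2$. Unique continuation gives $h\ne0$, so $d>0$.

If $\phi=P^\perp\phi$, then $|\phi|\lesssim\|\phi\|$ on $B(q,2r)$. Splitting the integral at $|x-\xi|=\sqrt\mu$ and using Hölder's inequality gives $|\omega\phi|_2\lesssim(\mu^{\nu/2}+\mu^{1/2})\|\phi\|$. Therefore, for all $\phi\in\dot H$,
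$$|\omega P^\perp\phi|_2\lesssim\mu^{1/4}\|P^\perp\phi\|,\qquad\|JP^\perp\|=\|P^\perp J\|\lesssim\mu^{1/4}.\tag{9}$$

Define $S_\xi:C^1(\overline B_{1/r})\to\dot H$ by
$$S_\xi\phi=P^\perp[(1-\chi)\phi^*(\cdot-\xi)].$$
These operators are uniformly bounded. They are uniformly bounded below on polynomials of bounded degree, because $S_\xi\phi=\phi^*(\cdot-\xi)$ outside $\Omega$. Put $\gamma_\xi=S_\xi1$. Green's formula gives
$$\|\gamma_q\|^2=(n-2)|S^{n-1}|H(q,q).$$

Let $F=V$, or let $F\in T_V$ with $\|F\|\lesssim1$. The definitions and (3) give
$$P^\perp F_{\mu,\xi}=\mu^\nu S_\xi[F^*(\mu\,\cdot)]=\mu^\nu\big(\ell(F)\gamma_\xi+O(\mu)\big).\tag{10}$$
By (2) and (3), $|F(y)|\lesssim|\ell(F)|(1+|y|)^{2-n}+(1+|y|)^{1-n}$. The last term is in $L^2$ for every $n\ge3$, so
$$|F_{\mu,\xi}|_{L^2(\Omega)}+|PF_{\mu,\xi}|_2\lesssim\mu+|\ell(F)|\mu^\nu|\log\mu|.\tag{11}$$

**Lemma 2.** *Let $u\in C^2(\overline\Omega)$ vanish on $\partial\Omega$.*

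*(i) $\|w\|\lesssim\tau+\varepsilon d$.*

*(ii) If $Z\in T_W$ and $\|Z\|\lesssim1$, then*
$$\big|\langle\Delta u+f(u),PZ\rangle+(h,P^\perp Z)\big|\lesssim\varepsilon d\|P^\perp Z\|+d\tau+\varepsilon d^2.$$

*(iii) If $\|a\|^2\ge e$, then $\|a\|\lesssim\mu\tau$.*

*Proof.* (i) Poincaré's inequality and (5) give $\|PLv\|\lesssim\tau+\varepsilon d$. Also
$$Lw=PLv-P^\perp Jv-Jh,\qquad\Pi_W^0w=\Pi_W^0h=\Pi_W^0Jh.$$
Now use (9) and the nondegeneracy estimate $\|w\|\lesssim\|Lw\|+\|\Pi^0_Ww\|$.

(ii) By (5) and (9),
$$(E'(u),P^\perp Z)=-(h,P^\perp Z)+O(\varepsilon d\|P^\perp Z\|).$$
Also $(E'(u),PZ)=-\langle\Delta u+f(u),PZ\rangle$. By (i) and (9), $|\omega v|_2\lesssim\tau+\varepsilon d$. It therefore suffices to prove
$$|(E'(W+v),Z)|\lesssim|\omega v|_2\|v\|+\|v\|^{2+1/n}.\tag{12}$$

If $n\le5$, then $p\ge7/3$. Since $LZ=0$, the left side equals
$$\Big|\int\big(f(W+v)-f(W)-f'(W)v\big)Z\Big|\lesssim\int\big(|W|^{p-2}v^2+|v|^p\big)|Z|\lesssim|\omega v|_2^2+\|v\|^p.$$

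If $n\ge6$, then $f$ is not $C^2$, and we use conformal invariance instead. By density, assume $v\in C_c^\infty(\mathbb R^n)$. Write $Z=D_XW$. Invariance gives $(E'(\phi),D_X\phi)=0$ for $\phi=W+v$ and for $\phi=v$. Since $E'(W)=0$,
$$\begin{aligned}(E'(W+v),Z)&=-\big(E'(W+v)-E'(W)-E'(v),\,D_Xv\big)\\&=\int\big(f(W+v)-f(W)-f(v)\big)D_Xv.\end{aligned}$$
For $p\le2$ we have $|f'(W+s)-f'(s)|\le p|W|^{p-1}$, so the bracket in the integral is $O(\omega^2|v|)$. By (4) and Hardy's inequality, $|\omega D_Xv|_2\lesssim\|v\|$. This proves (12).

(iii) By (6), $d\lesssim\|a\|$. Let $\theta>0$ be small. Compactness of $\mathcal K$ gives $R=R(\theta)$ and a function $a'$ supported in $B(\xi,R\mu)$ with $\|a'-a\|\le\theta\|a\|$. For small $\delta$ this ball lies in $\Omega$, and $|a'|_2\lesssim R\mu\|a\|$. Hence
$$\|a\|^2\lesssim-(Lv,a)\lesssim|(E'(u),a')|+(\theta+\varepsilon)d\|a\|\lesssim R\mu\tau\|a\|+(\theta+\varepsilon)\|a\|^2.$$
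Choose $\theta$, and then $\delta$, small. ∎

## 4. Two gradient inequalities

We choose an exponent $\beta\ge3$ and a relatively open set $\mathcal V\subset\mathcal K$ according to the theorem being proved.

**Case A.** Take $\beta=n$. Let
$$\mathcal K_\Sigma=\{gQ\in\mathcal K:\ g^{-1}(\infty)\in\Sigma\}.$$
On this compact set, $\ell=0$ and $b\ne0$. By the implicit function theorem, $\Sigma$ is open in the zero set of $\widetilde Q$. Hence $\mathcal K_\Sigma$ is open in $\mathcal K\cap\{\ell=0\}$. Choose a neighbourhood $\mathcal V$ of $\mathcal K_\Sigma$ such that $b\neq0$ on $\overline{\mathcal V}$ and $\overline{\mathcal V}\cap\{\ell=0\}=\mathcal K_\Sigma$.

**Cases B and C.** Take $\mathcal V=\mathcal K$. Let $\beta=n$ if $n\le4$, and $\beta=n-2$ if $n\ge5$.

In each case define
$$\mathcal R_\delta=\{u\in H^1_0:\ d<\delta_0,\ \mu<\delta,\ |\xi-q|<\delta,\ d^2<\mu^{\beta-1/2},\ V\in\mathcal V\}.$$
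On this set $d\le\mu^{5/4}$. In this section $u\in\mathcal R_\delta\cap C^2(\overline\Omega)$.

**Proposition 3.** *In all cases, for every $M$ there are $A$ and $\delta$ such that*
$$d^2\ge A\mu^\beta\quad\Longrightarrow\quad\mu\tau\ge Md^2.$$

*Proof.* Fix a large $A$, and suppose the implication fails along a sequence with $\delta\to0$. Then $\tau\le M\mu^{1/4}d$. Lemma 2(i) gives $\|w\|=o(d)$, so $\|h\|/d\to1$. If $\beta=n-2$, this contradicts $\|h\|\lesssim\mu^\nu$ when $A$ is large.

Let $\beta=n$. Then $\mu^{\nu+1}\le A^{-1/2}d$, so (10) gives $\|h-\mu^\nu\ell(V)\gamma_\xi\|\le d/4$. Consequently
$$|(h,\gamma_\xi)|\gtrsim d,\qquad|\ell(V)|\mu^\nu\asymp d,\qquad\mu\lesssim|\ell(V)|\lesssim\mu^{3/4}.$$

We claim that $|b(V)|/|\ell(V)|\to\infty$. In Case A this holds because $|b|\gtrsim1$. Otherwise $n\le4$, so $f$ is a polynomial and $\widetilde Q$ is real analytic. Łojasiewicz's inequality gives $|\nabla\widetilde Q|\gtrsim|\widetilde Q|^\vartheta$ near the zero set, with $\vartheta<1$. If $V=gQ$ and $x=g^{-1}(\infty)$, then
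$$|\ell(V)|\asymp|\widetilde Q(x)|,\qquad|\nabla\widetilde Q(x)|\lesssim|b(V)|+|\ell(V)|.$$
The claim follows.

Write $b=b(V)$, and define $F$ by $F^*=|b|^{-1}b\cdot\nabla V^*$. Since the Kelvin transform belongs to $G$, we have $F\in T_V$. Moreover $\|F\|\lesssim1$ and $\ell(F)=|b|$.

Put $Z=F_{\mu,\xi}$ and $\sigma=|b|\mu^\nu$. Then $d=o(\sigma)$ and $P^\perp Z=\sigma(\gamma_\xi+o(1))$. Lemma 2(ii) and (11) yield
$$d\sigma\lesssim\tau(\mu+\sigma|\log\mu|)+o(d\sigma)\le Md^2+o(d\sigma)=o(d\sigma),$$
a contradiction. ∎

**Proposition 4.** *In Cases A and B there is $m\ge\beta$, with $m=n$ in Case A, such that for small $\delta$*
$$\mu^m\lesssim d^2\lesssim\mu\tau.\tag{13}$$

*Proof in Case A.* Write $\ell=\ell(V)$ and $b=b(V)$. We have $V^*(\mu y)=\ell+\mu b\cdot y+O(\mu^2)$ in $C^1(\overline B_{1/r})$. Thus (10) gives
$$\|h\|\asymp\mu^\nu(|\ell|+\mu),$$
which proves the first inequality.

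Define $F\in T_V$ by
$$F^*=\Lambda V^*+\ell\,|b|^{-2}\,b\cdot\nabla V^*,$$
and put $Z=F_{\mu,\xi}$. The function $F^*-(\nu+1)V^*$ vanishes at $0$, and its gradient is $O(|y|+|\ell|)$. By (10) and (11),
$$P^\perp Z=(\nu+1)h+O(\mu\|h\|),\qquad|PZ|_2\lesssim\mu+d|\log\mu|\lesssim\mu.$$
Lemma 2(ii) gives $\|h\|^2\lesssim\mu\tau+\varepsilon d^2$. Lemma 2(i) gives the same bound for $\|w\|^2\le d\|w\|$. Adding the two bounds proves (13).

*Proof in Case B.*

**Step 1: limits of the tails.** We use the doubling inequality of Garofalo and Lin [GL]. If $|\Delta\psi|\le C_0|\psi|$ in $B_4$ and $|\psi|_{L^2(B_4)}\le C_0|\psi|_{L^2(B_1)}$, then
$$|\psi|_{L^2(B_{2s})}\le2^{m_1}|\psi|_{L^2(B_s)}\qquad(0<s\le1),$$
with $m_1=m_1(n,C_0)$. By compactness and unique continuation, this applies uniformly to $V^*$, $V\in\mathcal K$.

Set $N=|V^*(\mu\,\cdot)|_{L^2(B_1)}$. Then $N\gtrsim\mu^{m_1}$. The function $\phi_\mu=V^*(\mu\,\cdot)/N$ satisfies
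$$|\Delta\phi_\mu|\lesssim\mu^2|\phi_\mu|,\qquad|\phi_\mu|_{L^2(B_R)}\lesssim R^{m_1}\quad(1\le R\le1/\mu).$$
Along any sequence with $\mu\to0$, a subsequence of $\phi_\mu$ therefore converges in $C^1_{\rm loc}$ to a nonzero harmonic polynomial $\phi$ of degree at most $m_1$. By (10), $\|h\|\asymp\mu^\nu N$ for small $\mu$. This proves the first inequality in (13).

**Step 2: a positive flux.** For such a polynomial, let $\Gamma=\phi^*(\cdot-q)-S_q\phi$. It is harmonic in $\Omega\setminus\{q\}$, singular at $q$, and zero on $\partial\Omega$. The field
$$\mathbf X_q[\Gamma]=\big(\nu\Gamma+(x-q)\cdot\nabla\Gamma\big)\nabla\Gamma-\tfrac12|\nabla\Gamma|^2(x-q)$$
is divergence free. Its flux through a small sphere around $q$ is therefore
$$\mathcal B=\tfrac12\int_{\partial\Omega}(\partial_{\mathbf n}\Gamma)^2\,(x-q)\cdot\mathbf n.$$
We claim that $\mathcal B>0$.

If $\Omega$ is star-shaped with respect to $q$, then $(x-q)\cdot\mathbf n\ge0$, with strict inequality on a nonempty open set. By unique continuation, $\partial_{\mathbf n}\Gamma$ cannot vanish on that set. So $\mathcal B>0$.

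Now suppose $\mathcal B\le0$ for points $q_j\to\partial\Omega$ and polynomials $\phi_j$. Translate $q_j$ to $0$, rotate, and rescale by $\operatorname{dist}(q_j,\partial\Omega)$. This preserves the class of polynomials and the sign of the flux. The domains converge to $\{x_n<1\}$. After normalization, a subsequence satisfies $\phi_j\to\phi\ne0$.

The harmonic parts of $\Gamma_j$ are uniformly bounded by the maximum principle. They converge to the unique bounded harmonic function in the half-space with boundary values $\phi^*$. Thus
$$\Gamma_j\to\Gamma_\infty=\phi^*(x)-\phi^*(x',2-x_n).$$
Since $\mathbf X_0[\Gamma_\infty]=O(|x|^{3-2n})$, there is no flux at infinity. The fluxes through $\partial B_{1/2}$ therefore converge to $\frac12\int_{x_n=1}(\partial_n\Gamma_\infty)^2>0$, a contradiction. This proves the claim.

**Step 3: the second inequality.** Suppose $\mu\tau=o(d^2)$ along a sequence with $\delta\to0$. Lemma 2(i) gives $\|w\|=o(d)$, so $d\asymp\sigma:=\mu^\nu N$. By Step 1, along a subsequence,
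$$u/\sigma=(W-h+w)/\sigma\to\Gamma\quad\text{in }H^1(\Omega\setminus \overline B(q,2r)).$$
Put $\Lambda_\xi u=\nu u+(x-\xi)\cdot\nabla u$. By (10) and (11),
$$|\Lambda_\xi u|_{L^2(\Omega)}\lesssim d+\mu+(d+\mu^{\nu+1})|\log\mu|\lesssim\mu.$$
The Pohozaev identity gives
$$-\int\nabla\chi\cdot\Big(\mathbf X_\xi[u]+\frac{|u|^{p+1}}{p+1}(x-\xi)\Big)=\int\chi\,(\Delta u+f(u))\,\Lambda_\xi u=O(\mu\tau).$$
Dividing by $\sigma^2$ and passing to the limit gives $\mathcal B=0$. This contradicts Step 2. ∎

## 5. Proofs of Theorems A and B

From now on $\delta$ is small and fixed.

### A priori control

**Lemma 5.** *Suppose a solution stays in $\mathcal R_\delta$ on $[t_0,T]$, with $a(T)=0$ and $e(t_0)\lesssim\mu(t_0)^\beta$. Then, uniformly in $t_0$ and $T$,*
$$0<e\asymp d^2\lesssim\mu^\beta\qquad\text{on }[t_0,T].$$

*Proof.* By (6), $e(T)\ge c_0d(T)^2>0$. Since $e$ is nonincreasing, it is positive throughout.

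Wherever $\|a\|^2\ge e$, Lemma 2(iii) and (7) give
$$\Big|\frac d{dt}\|a\|^2\Big|\le C\tau^2=-C\dot e.$$
If $\|a(t)\|^2>e(t)$, integrate this up to the first later time at which $\|a\|^2=e$. Such a time exists because $a(T)=0$. We obtain $\|a(t)\|^2\lesssim e(t)$. Hence $d^2\asymp e$ by (6).

Next, (7) gives
$$\frac d{dt}\log\frac e{\mu^\beta}\le-\frac\tau{e\mu}(\mu\tau-Ce).$$
By Proposition 3 with $M$ large, the right side is nonpositive whenever $e/\mu^\beta$ exceeds a fixed constant. So $e\lesssim\mu^\beta$. ∎

### Initial data

Let $\mu_0$ be small. Take $W_0\in\mathcal M$ with $\mu(W_0)\asymp\mu_0$ and $|\xi(W_0)-q|\le\delta/2$. Take $\alpha\in N_{W_0}$ and $\phi\in\mathcal X$. Assume
$$\|P^\perp W_0\|+\|\phi\|\lesssim\mu_0^{\beta/2},\qquad\|\alpha\|\le\mu_0^{\beta/2-1/8},$$
and set
$$u_0=P(W_0+\alpha)+\phi.\tag{14}$$
Since $J\ge I$ on $N_{W_0}$, (9) gives $\|P^\perp\alpha\|\lesssim\mu_0^{1/4}\|\alpha\|$. Thus
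$$v_0:=u_0-W_0=\alpha+O(\mu_0^{\beta/2}).$$
We have $\|W(u_0)-W_0\|\le2\|v_0\|$. As $\mathcal M$ is $C^2$, the component of $W(u_0)-W_0$ normal to $T_{W_0}$ is $O(\|v_0\|^2)$. Together with (5), this gives, for some $c_1>0$,
$$a(u_0)=\alpha+O(\mu_0^{\beta/2}),\qquad e(u_0)\le C\mu_0^\beta-c_1\|\alpha\|^2,\qquad d(u_0)^2\lesssim\mu_0^{\beta-1/4}.\tag{15}$$

### A continuation lemma

Let $\mathcal P\subset\mathbb R^\kappa\times\mathbb R^j$ be a product of open balls. Let $u^\pi$ solve (1), with data at time $t_0$ depending continuously on $\pi\in\overline{\mathcal P}$.

Let $\mathcal C\subset\mathcal R\subset[t_0,\infty)\times\mathcal R_\delta$, where $\mathcal R$ is open and $\mathcal C$ is closed in $[t_0,\infty)\times H^1_0$. Assume $\mu$ has a positive lower bound on $\mathcal C$ for bounded times.

Let $\mathcal O$ be the open set of pairs $(T,\pi)$, $\pi\in\mathcal P$, such that $u^\pi$ exists on $[t_0,T]$ and its graph there lies in $\mathcal R$. Given a continuous $\psi:\mathcal R\to\mathbb R^j$, define on $\mathcal O$
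$$\Phi(T,\pi)=\big(a(u^\pi(T)),\ \psi(T,u^\pi(T))\big).$$

**Lemma 6.** *Assume the following.*

1. *$\{t_0\}\times\mathcal P\subset\mathcal O$, and $\Phi(t_0,\cdot)$ has nonzero degree.*
2. *At every zero $(T,\pi)$ of $\Phi$, the parameter $\pi$ lies in a fixed compact subset of $\mathcal P$, and the graph of $u^\pi$ on $[t_0,T]$ lies in $\mathcal C$.*

*Then there are zeros $(T_i,\pi_i)$ with $T_i\to\infty$ and $\pi_i\to\pi$, and $u^\pi$ is global.*

*Proof.* The set $\mathcal O$ deformation retracts onto $\{t_0\}\times\mathcal P$, so it is contractible. The vector bundle with fibres $N_{W(u^\pi(T))}$ is therefore trivial. We may regard $\Phi$ as a map into $\mathbb R^{\kappa+j}$.

Consider zeros with $T_i\to T\le\infty$ and $\pi_i\to\pi$. By continuous dependence, the graph of $u^\pi$ lies in $\mathcal C$ up to time $T$, as long as the solution exists. By (8), it cannot blow up at a finite time $\le T$.

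Hence the zeros with bounded $T$ form a compact subset of $\mathcal O$. Homotopy invariance of the Brouwer degree now gives a zero for every $T$. Let $T\to\infty$ and apply the preceding paragraph again. ∎

### Completion of the proofs

Take $t_0=0$. Choose $V_0\in\mathcal K_\Sigma$ in Case A. In Case B choose any $V_0\in\mathcal K$ with $\ell(V_0)=0$, which is possible because $Q$ changes sign.

Put $W_0=(V_0)_{\mu_0,\xi_0}$. By (10), $\|P^\perp W_0\|\lesssim\mu_0^{n/2}$. We use the data (14) with $\phi=0$ and parameters
$$\|\alpha\|<\mu_0^{\beta/2-1/8},\qquad|\xi_0-q|<\delta/2,$$
identifying the spaces $N_{W_0}$ by translation. Let $\mathcal R=[0,\infty)\times\mathcal R_\delta$ and $\psi=\xi-q$.

For small $\mu_0$, the data lie in $\mathcal R_\delta$, and (15) gives
$$\Phi(0,\pi)=\big(\alpha+O(\mu_0^{\beta/2}),\ \xi_0-q+O(\mu_0)\big).$$
This map has degree $\pm1$.

Now let $(T,\pi)$ be a zero. Lemma 5 applies, and (15) gives $\|\alpha\|\lesssim\mu_0^{\beta/2}$.

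*Upper bound for $\mu$.* By (13), $e\lesssim\mu\tau\lesssim e^{1/m}\tau$. Since $\dot e=-\tau^2$,
$$\frac d{dt}e^{-(m-2)/m}\gtrsim1,\qquad-\frac d{dt}e^{1/m}\gtrsim\tau.$$
Using $|\dot\xi|\lesssim\tau$, we obtain for $0\le t\le t'\le T$
$$\mu(t)+|\xi(t)-\xi(t')|\lesssim e(t)^{1/m}\lesssim\min\{\mu_0^{\beta/m},\ t^{-1/(m-2)}\}.\tag{16}$$
Since $\xi(T)=q$, this also bounds $|\xi(t)-q|$, and it gives $|\xi_0-q|\lesssim\mu_0^{\beta/m}$.

*Lower bound for $\mu$.* If $\mu(t)<\mu(0)/2$, choose $s<t$ with $\mu(s)=2\mu(t)$. Then
$$\mu(t)\lesssim\int_s^t\tau\le\sqrt{t\,e(s)}\lesssim\sqrt t\,\mu(t)^{\beta/2}.$$
Thus at all times
$$\mu(t)\gtrsim\min\{\mu_0,\ t^{-1/(\beta-2)}\}.\tag{17}$$

Define $\mathcal C$ by (17) and the conditions
$$d^2\le C\mu^\beta,\qquad\mu+|\xi-q|\le C\mu_0^{\beta/m},\qquad V\in\overline{\mathcal V}.$$
In Case A, (10) gives $|\ell(V)|\lesssim\mu$ on $\mathcal C$, whereas $|\ell|$ has a positive lower bound on $\partial\mathcal V$. So $\mathcal C\subset\mathcal R$ in both cases when $\mu_0$ is small.

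Lemma 6 now gives a global solution, and all the estimates pass to the limit. This solution forms a $Q$-bubble at $q$. By (8), for large $t$,
$$t^{\nu/(m-2)}\lesssim|u(t)|_\infty\lesssim t^{\nu/(\beta-2)}.$$
This proves Theorem B. In Case A we have $m=\beta=n$, which gives the estimates of Theorem A.

For A(a), note that $\ell(V(t))\to0$ implies $\operatorname{dist}(V(t),\mathcal K_\Sigma)\to0$. Under the transitivity assumption, any two elements of $\mathcal K_\Sigma$ differ by a Möbius map fixing $\infty$. This map is a similarity, and the normalization of $\mathcal K$ forces it to lie in $O(n)$.

For A(b), fix $\xi_0=q$ and any $\phi\in\mathcal X$ with $\|\phi\|<\mu_0^{n/2}$. Repeat the argument with $j=0$. Estimate (16) shows that $\xi(t)$ stays within $C\mu_0$ of $q$ and converges at the stated rate. Take $\mathcal U=\{PW_0+\phi:\|\phi\|<\mu_0^{n/2}\}$ and $\mathcal Y=PN_{W_0}$. ∎

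## 6. Proof of Theorem C

**Setup.** Choose a chart $Q_z=\exp(\sum z_iX_i)Q$ of $\mathcal M$ near $Q$. It is $C^2$ with values in $C^1(S^n)$. Since $n\ge5$, the following functions are $C^1$ near $z=0$:
$$\mathsf g_{ij}(z)=\langle\partial_iQ_z,\partial_jQ_z\rangle,\qquad\mathcal F_i(z)=-\frac{\langle\Lambda Q_z,\partial_iQ_z\rangle}{n-4}-\frac{\|\gamma_q\|^2}{c_*}\ell(Q_z)\ell(\partial_iQ_z).$$
Here $\partial_i=\partial/\partial z_i$. Since $\ell(\Lambda Q)=-\nu\ell(Q)$, balance means that
$$\langle\Lambda Q,Z\rangle=-\frac{|\Lambda Q|_2^2}{\nu\ell(Q)}\,\ell(Z)\qquad(Z\in T_Q).$$
The choice of $c_*$ then gives $\mathcal F(0)=0$. Write $\mathsf g^{-1}\mathcal F(z)=\mathsf Az+o(|z|)$.

Put $\sigma=\frac1{4(n-4)}$. Choose $\eta\in(0,\sigma)$ such that $\mathsf A+\eta I$ has no eigenvalue on the imaginary axis. Let $\Pi^s,\Pi^u$ be its stable and unstable projections.

For large $t_0$, let $\mathcal R$ consist of the pairs $(t,u)\in[t_0,\infty)\times\mathcal R_\delta$ with
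$$W(u)=(Q_z)_{\lambda(t),q},\qquad|z|<t^{-\eta}.$$
On this set $\mu\asymp\lambda$ and $|\xi-q|\lesssim\lambda$. Take $\psi=\Pi^uz$.

Use the data (14) with $\phi=0$, $\mu_0=\lambda(t_0)$ and $W_0=(Q_{z_0})_{\mu_0,q}$. The parameters are
$$\|\alpha\|<\mu_0^{\nu-1/8},\qquad z_0\in\operatorname{ran}\Pi^u,\quad|z_0|<\tfrac12t_0^{-\eta},$$
where $N_{W_0}$ is identified with $N_Q$ by the group action. Since $\lambda^{\nu-1}\asymp t^{-1/2}$, we have $z(t_0)=z_0+O(t_0^{-1/2})$. Together with (15), this verifies the first hypothesis of Lemma 6.

**The equation for $z$.** Consider a zero $(T,\pi)$. Lemma 5 and (15) give $d^2\asymp e\lesssim\lambda^{n-2}$ and $\|\alpha\|\lesssim\mu_0^\nu$. In particular $\varepsilon\lesssim t^{-\sigma}$.

Put $Z_i=(\partial_iQ_z)_{\lambda,q}$ and $\Theta=\tau/\lambda+1/t$. We have
$$\dot W=\sum_i\dot z_iZ_i+\frac{(\Lambda Q_z)_{\lambda,q}}{(n-4)t}.$$
By (7) and Cauchy–Schwarz,
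$$|\dot z|\lesssim\Theta,\qquad\int_t^{\min(3t,T)}\Theta\lesssim1+\frac{\sqrt{te(t)}}{\lambda(t)}\lesssim1.\tag{18}$$
Lemma 2(ii), and (10) with centre $q$ and scale $\lambda$, give
$$\langle u_t,Z_i\rangle=-\lambda^{n-2}\|\gamma_q\|^2\ell(Q_z)\ell(\partial_iQ_z)+O(\varepsilon\lambda^{n-2}+\lambda^\nu\tau).$$

On the other hand, $|v|_2\lesssim\lambda^\nu$. Inside $\Omega$ this follows from Sobolev's inequality, and outside it follows from $v=-W$ and $n\ge5$. Also $|Z_i|_2\lesssim\lambda$ and $|\dot Z_i|_2\lesssim\lambda\Theta$. With $k_i=\langle v,Z_i\rangle$, we get
$$|k_i|\lesssim\lambda^{\nu+1},\qquad\langle u_t,Z_i\rangle=\langle\dot W,Z_i\rangle+\dot k_i+O(\lambda^{\nu+1}\Theta).$$
Comparing the two formulas and dividing by $\lambda^2$ yields
$$\mathsf g(z)\dot z+\lambda^{-2}\dot k=t^{-1}\mathcal F(z)+O(t^{-\sigma}\Theta).$$

**Closing the estimate.** Set
$$y=t^\eta\big(z+\lambda^{-2}\mathsf g(z)^{-1}k\big),\qquad s=\log t.$$
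Then $y=t^\eta z+O(t^{\eta-1/2})$, and
$$\frac{dy}{ds}=(\mathsf A+\eta I)y+o(1)+O(t^{\eta-\sigma}\,t\Theta).$$
Here $o(1)$ tends to zero as $t_0\to\infty$, uniformly in $t$, $T$ and $\pi$. By (18), the error terms have integral $o(1)$ on every unit interval in $s$.

Moreover, $\Pi^sy=o(1)$ at the initial time and $\Pi^uy=o(1)$ at the final time. Integrating the stable part forward and the unstable part backward gives $\sup|y|=o(1)$. For large $t_0$ we conclude that $|z|\le\frac14t^{-\eta}$ and $|z_0|\le\frac14t_0^{-\eta}$.

Lemma 6 therefore applies with
$$\mathcal C=\{|z|\le\tfrac14t^{-\eta},\ d^2\le C\lambda^{n-2}\}.$$
It gives a global solution with $\|u-Q_{\lambda,q}\|\lesssim t^{-\eta}$. Moving the initial time to zero preserves this estimate.

Finally, (8) gives $|u|_\infty\lesssim\lambda^{-\nu}$. The gradient estimate for the heat semigroup over time $\lambda^2$ then gives $|\nabla u|_\infty\lesssim\lambda^{-\nu-1}$. The functions $\lambda^\nu u(q+\lambda\,\cdot,t)-Q$ are thus uniformly Lipschitz. They tend to zero in $L^{p+1}$, and hence uniformly. ∎

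## 7. Examples

**A criterion for balance.** Suppose $\ell(Q)\neq0$ and $Q$ is invariant under a compact subgroup of $O(n)$ that fixes no nonzero element of $\mathbb R^n$ or of $\mathfrak{so}(n)$. Averaging any $D_XQ$ over this group gives a multiple of $\Lambda Q$. Both $\ell$ and $\langle\Lambda Q,\cdot\rangle$ are invariant under the group, so $Q$ is balanced.

**Crowns.** Musso and Wei [MW] proved that the crowns $Q_k$ are nondegenerate, at least along a sequence $k\to\infty$. For $n=3$ we quote this result as it is stated and used in [SWY]. The crowns are invariant under rotation by $2\pi/k$ in the $(x_1,x_2)$-plane and are even in $x_2,\dots,x_n$. Also $\ell(Q_k)=Q_k(0)\ne0$. Hence they are balanced when $n\ge5$.

For $n=3$ and large $k$, their nodal sets are regular by [SWY, §2]. The remaining dimensions are simpler.

**Lemma 7.** *If $n\ge4$ and $k$ is large, then $\nabla\widetilde Q_k\ne0$ on the zero set of $\widetilde Q_k$.*

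*Proof.* Let $U=(2/(1+|x|^2))^\nu$. By [DMPP], as summarized in [MW, §§1–2], up to a constant factor
$$Q_k=U-\sum_{j=0}^{k-1}U_j+o(1)\Big(U+\sum_jU_j\Big)$$
uniformly. Here $U_j=U_{\mu_k,\xi_j}$, and
$$\xi_j=\sqrt{1-\mu_k^2}\,(e^{2\pi ij/k},0),\qquad\mu_k^\nu\sum_{j=1}^{k-1}\Big(1-\cos\frac{2\pi j}k\Big)^{-\nu}\to1.$$

At zeros of $Q_k$ we have $\sum U_j/U\to1$. This ratio is $O(R^{3-n}+k^{3-n})$ at distance at least $R/k$ from all the $\xi_j$, including at infinity. It is large within distance $\theta/k$ of some $\xi_j$ when $\theta$ is small. So every zero lies at distance comparable to $1/k$ from the nearest $\xi_j$.

By symmetry, it suffices to work near $\xi_0$, in the variable $x=\xi_0+2\pi y/k$. There
$$Q_k\to1-\frac{\Psi(y)}{2\zeta(n-2)},\qquad\Psi(y)=\sum_{j\in\mathbb Z}|y-je_2|^{2-n},$$
where $\zeta$ is the Riemann zeta function. Elliptic estimates make this convergence $C^1_{\rm loc}$ away from the poles.

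The function $\Psi$ has negative derivative in the distance to the axis $\mathbb Re_2$. On the axis it is strictly convex between consecutive poles. Its only critical points are thus the half-integer points of the axis, where
$$\Psi=2(2^{n-2}-1)\zeta(n-2)\ne2\zeta(n-2).$$
Zero is therefore a regular value of the limit, and the lemma follows. ∎

Theorem A consequently gives solutions with $|u(t)|_\infty\asymp\sqrt t$ at every point of every smooth bounded domain, in every dimension $n\ge3$.

**Other profiles.** Neves and Pistoia [NP] proved nondegeneracy of an $O(k)\times O(k)$-invariant solution in all large dimensions $n=2k-1$. Its nodal set is a single regular orbit $S^{k-1}\times S^{k-1}$, so Theorem A applies, including part (a). In their coordinates it is invariant under $O(k)\times O(k-1)$ and has $\ell\neq0$, so Theorem C applies too. Theorem B applies to other nondegenerate families, such as those of [MMW, LS], without any information on their nodal sets.

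## References

- [AD] G. Ageno, M. del Pino, *Infinite time blow-up for the three dimensional energy critical heat equation in bounded domains*, arXiv:2301.10442.
- [CDM] C. Cortázar, M. del Pino, M. Musso, *Green's function and infinite-time bubbling in the critical nonlinear heat equation*, J. Eur. Math. Soc. 22 (2020).
- [DKM] T. Duyckaerts, C. Kenig, F. Merle, *Solutions of the focusing nonradial critical wave equation with the compactness property*, arXiv:1402.0365.
- [DMPP] M. del Pino, M. Musso, F. Pacard, A. Pistoia, *Large energy entire solutions for the Yamabe equation*, J. Differential Equations 251 (2011).
- [DMWZ] M. del Pino, M. Musso, J. Wei, Y. Zheng, *Sign-changing blowing-up solutions for the critical nonlinear heat equation*, arXiv:1811.00039.
- [GK] V. Galaktionov, J. King, *Composite structure of global unbounded solutions of nonlinear heat equations with critical Sobolev exponents*, J. Differential Equations 189 (2003).
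- [GL] N. Garofalo, F.-H. Lin, *Unique continuation for elliptic operators: a geometric-variational approach*, Comm. Pure Appl. Math. 40 (1987).
- [KM] K. Kim, F. Merle, *Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation*, arXiv:2601.12517.
- [LS] Z. Liu, L. Sun, *Nondegeneracy for double-crown nodal solution of Yamabe equation*, arXiv:2612.05784.
- [MMW] M. Medina, M. Musso, J. Wei, *Desingularization of Clifford torus and nonradial solutions to the Yamabe problem with maximal rank*, J. Funct. Anal. 276 (2019).
- [MRS] A. Malchiodi, M. Rupflin, B. Sharp, *Łojasiewicz inequalities near simple bubble trees*, arXiv:2007.07017.
- [MW] M. Musso, J. Wei, *Nondegeneracy of nodal solutions to the critical Yamabe problem*, Comm. Math. Phys. 340 (2015).
- [NP] S. Neves, A. Pistoia, *Nondegeneracy of low-energy nodal solutions to the Yamabe equation*, arXiv:2610.40960.
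- [QS] P. Quittner, P. Souplet, *Superlinear Parabolic Problems*, 2nd ed., Birkhäuser, 2019.
- [R] M. Rupflin, *Łojasiewicz inequalities for almost harmonic maps near simple bubble trees*, arXiv:2101.05527.
- [SWY] L. Sun, J. Wei, W. Yang, *On Brezis' first open problem: a complete solution*, arXiv:2503.06904.
- [Y] X. Yuan, *Construction of excited multi-solitons for the focusing 4D cubic wave equation*, J. Funct. Anal. 282 (2022).
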